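\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\scrA}{\mathcal{A}}
\newcommand{\scrD}{\mathcal{D}}
\newcommand{\scrL}{\mathcal{L}}
\newcommand{\scrM}{\mathcal{M}}
\newcommand{\scrN}{\mathcal{N}}
\newcommand{\scrS}{\mathcal{S}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Spin}{Spin}
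\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dd}{\,d}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\title[Counting points and planes]{Counting points and planes in hyperbolic
$3$-space beyond the exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be an integral quadratic form of signature $(1,3)$, and let $N(X,w)$
count the solutions of $Q(v)=n\neq0$ in given congruence classes whose height
relative to $w\in\HH^3$ is at most $X$. We prove an asymptotic formula for
$N(X,w)$ with error $O(X^{10/7+\varepsilon})$ for every $w$. This improves the
Lax--Phillips exponent $3/2$ for the orbit of $j$ under the Picard group, and
for orbits of rational planes under congruence groups. If $w$ satisfies an
explicit Diophantine condition, for instance if $w$ is algebraic but not
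rational, then the error is $O(X^{4/3+\varepsilon})$, and the conjectured bound
$O(X^{1+\varepsilon})$ holds in mean square.

The proof transforms the count into a sum of Kloosterman sums for the Weil
representation. A resolvent estimate bounds their zeta functions on average
over the frequency, and this reduces the problem to counting pairs of dual
vectors with equal norms and almost equal heights.
\end{abstract}
\maketitle

\section{Introduction}
Let $L$ be an even lattice of signature $(1,3)$, with bilinear form
$(\cdot,\cdot)$ and quadratic form $Q(v)=\frac12(v,v)$, and let
$V=L\otimes\RR$. We identify $\HH^3$ with one sheet of the hyperboloid
$(w,w)=1$. Given $w\in\HH^3$, we decompose each $v\in V$ as
\[
  v=v_0w+v',\qquad v_0=(v,w),\qquad |v'|^2=-(v',v'),\qquad
  |v|^2=v_0^2+|v'|^2,
\]
so that $2Q(v)=v_0^2-|v'|^2$. Fix an integer $n\neq0$ and a function
$a:L\to\RR$ that is periodic modulo a sublattice of finite index. The subject
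of this paper is the sum
\begin{equation}
  \label{eq:counting}
  N(X,w):=\sum_{\substack{v\in L,\ Q(v)=n\\ |v_0|\le X}}a(v),\qquad X\ge2.
\end{equation}

If $n>0$, a solution of $Q(v)=n$ determines a point $p_v$ of $\HH^3$, and
$|v_0|=\sqrt{2n}\cosh\dist(w,p_v)$. If $n<0$, it determines the plane
$\Pi_v=v^\perp\cap\HH^3$, and $|v_0|=\sqrt{2|n|}\sinh\dist(w,\Pi_v)$. The
solutions form finitely many orbits under an arithmetic lattice, so
\eqref{eq:counting} is an instance of the hyperbolic lattice point problem. In
this problem the spectral theory of $\HH^3$ gives the error exponent $3/2$
pointwise and $4/3$ in mean square \cite{LP,Laaksonen}. The expected exponent
is $1$.

We call $w$ \emph{Diophantine} if, for every $\varepsilon>0$,
\begin{equation}
  \label{eq:dioph}
  |m'|\gg_\varepsilon|m|^{-1-\varepsilon}\qquad\text{for all }m\in L-\{0\}.
\end{equation}
In other words, the angle between $w$ and a rational line of height $H$ is
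$\gg H^{-2-\varepsilon}$.

\begin{thm}
\label{thm:main}
There is a constant $c=c(L,n,a)$ such that $E(X,w):=N(X,w)-cX^2$ satisfies the
following bounds for every $\varepsilon>0$.
\begin{enumerate}[(i)]
\item For every $w\in\HH^3$,
\[
  E(X,w)\ll X^{10/7+\varepsilon},\qquad
  \bigg(\frac1X\int_X^{2X}|E(x,w)|^2\dd x\bigg)^{1/2}\ll X^{6/5+\varepsilon}.
\]
\item If $w$ is Diophantine, then
\[
  E(X,w)\ll X^{4/3+\varepsilon},\qquad
  \bigg(\frac1X\int_X^{2X}|E(x,w)|^2\dd x\bigg)^{1/2}\ll X^{1+\varepsilon}.
\]
\end{enumerate}
The implied constants depend on $L$, $n$, $a$, $w$ and $\varepsilon$.
\end{thm}

\begin{rmk}
\label{rmk:roth}
Suppose that, in some basis of $L$, the ratio $\alpha=w_1/w_2$ of two
coordinates of $w$ is an algebraic irrational. Then $w$ is Diophantine. Indeed,
$|m'|\gg|m_1-\alpha m_2|$, so Roth's theorem gives \eqref{eq:dioph} unless
$m_1=m_2=0$, in which case $|m'|\gg|m|$. There are $O(H^3)$ rational lines of
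height $H$, so the points that are not Diophantine form a set of Hausdorff
dimension at most $2$.
\end{rmk}

Theorem~\ref{thm:main} applies to a single orbit whenever that orbit is defined
by congruence conditions. Appendix~\ref{app:orbits} verifies this in the
following cases.

\begin{cor}
\label{cor:orbits}
Let $(\Gamma,\Omega)$ be one of the following pairs:
\begin{enumerate}[(a)]
\item the Picard group $\PSL(2,\ZZ[i])$ and the point $j$ of the upper
  half-space;
\item the integral orthogonal group of $kx_1^2-x_2^2-x_3^2-x_4^2$, for an
  integer $k\ge1$, and the point determined by $(1,0,0,0)$;
\item a congruence subgroup of $\Spin(L\otimes\QQ)$, and the plane $\Pi_v$ for
  any $v\in L$ with $Q(v)<0$.
\end{enumerate}
Then there is a constant $c_{\Gamma,\Omega}$ such that
\[
  \#\{\Omega'\in\Gamma\Omega:\cosh\dist(w,\Omega')\le X\}-c_{\Gamma,\Omega}X^2
\]
satisfies all the bounds of Theorem~\ref{thm:main}. In particular, for the
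Picard group $\Gamma$ and every $w\in\HH^3$,
\begin{equation}
  \label{eq:picard}
  \#\{\gamma\in\Gamma:\cosh\dist(w,\gamma j)\le X\}
  =\frac{2\pi X^2}{\vol(\Gamma\backslash\HH^3)}+O(X^{10/7+\varepsilon}).
\end{equation}
\end{cor}

\begin{rmk}
Cherubini and Katsivelos \cite{CK} record that, in the count of an orbit around
one of its own points, the exponent $3/2$ has not been lowered for any group or
any point. Formula \eqref{eq:picard} lowers it at $w=j$, and also at every
other centre. At centres such as $w=\sqrt2+j$ we obtain the conjectured
exponent in mean square. Cases (b) and (c) include cocompact groups, for
example $k=7$.

We do not prove the conjectured pointwise bound, and we do not treat arbitrary
orbits of points. The points $p_v$ are rational, and for $n>0$ congruence
conditions in general define only a finite union of orbits.
\end{rmk}

\begin{rmk}
\label{rmk:history}
\leavevmode
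\begin{enumerate}[(1)]
\item The exponent $3/2$ for orbits of points is due to Lax and Phillips
  \cite{LP}; see also \cite{EGM}. Phillips and Rudnick \cite{PR} proved
  $\Omega$-results with exponent $1$. For the main terms in counting problems
  on homogeneous varieties, see Duke--Rudnick--Sarnak \cite{DRS} and
  Borovoi--Rudnick \cite{BR}.

\item Laaksonen \cite{Laaksonen} proved the bound $O(X^{3/2})$ for planes in
  the cocompact case. He obtained $O(X^{4/3}(\log X)^{1/2})$ for the root mean
  square, and raised the question of improving this estimate.
  Corollary~\ref{cor:orbits}(c) improves both bounds at every centre.

\item Chatzakos and Dimakis \cite{CD} recently proved the conjectured pointwise
  bound for orbits of cocompact lattices at almost every centre; see also
  Voskou \cite{Voskou}. The argument in \cite{CD} uses the Borel--Cantelli
  lemma and gives no information at a prescribed centre. In dimension two,
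  Chatzakos, Cherubini, Lester and Risager \cite{CCLR} saved a power of
  $\log X$ over Selberg's bound at certain pairs of Heegner points.

\item We use the delta method of Duke, Friedlander and Iwaniec \cite{DFI}.
  Combined with Weil's bound as in Heath-Brown \cite{HB}, it gives the error
  $O(X^{3/2+\varepsilon})$ for smooth counts in four variables. We adapt the
  size of the moduli to a thin region, as in Sardari \cite{Sardari}. Ganguly
  and Guria \cite{GG} use the spectral theory of Kloosterman sums in smooth
  counts for the determinant form.

\item Our source of cancellation in the sum over moduli is the method of
  Selberg \cite{Selberg} and Goldfeld--Sarnak \cite{GS}; see
  \cite[Section~5]{AA} for the vector-valued case. Adding Parseval's identity
  to their argument gives an average over the frequency, which takes the place
  of a spectral large sieve inequality (cf.~\cite{DI}).

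\item Rudnick and Sarnak \cite{RS} observed that eigenfunctions with non-zero
  sum over the points $p_v$ are theta lifts, and so form a sparse family. We do
  not use this fact, but it explains why an improvement is possible. Rational
  centres lead to sums like those in the prime geodesic theorem, and there we
  balance Weil's bound against a spectral bound, as in \cite{LS,BBHM}.
\end{enumerate}
\end{rmk}

\begin{rmk}
\label{rmk:conventions}
The sum \eqref{eq:counting} is linear in $a$ and vanishes for odd $a$, so we
may take $a$ to be even and non-negative. Let $L^*$ be the dual lattice. After
replacing $L$ by a sublattice and extending $a$ by zero, we may also suppose
that $a$ is a function on $L^*/L$, supported on classes on which $Q$ is
integral. From now on $v$ runs over $L^*$. Condition \eqref{eq:dioph} is the
same for all commensurable lattices.

We write $e(x)=e^{2\pi ix}$ and $\widehat f(\xi)=\int f(x)e(-x\xi)\dd x$. The
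number $\varepsilon>0$ is arbitrarily small, $A$ is arbitrarily large, and both
may change from line to line.
\end{rmk}

\textbf{Organization:} Section~\ref{sec:zeta} contains the estimates for
Kloosterman sums. In Section~\ref{sec:dual} we turn a smoothed count in a thin
shell into a sum over dual vectors. Section~\ref{sec:pairs} bounds this sum by
a count of pairs of dual vectors and carries out that count.
Theorem~\ref{thm:main} is deduced in Section~\ref{sec:bounds}, and
Corollary~\ref{cor:orbits} in the appendix.

\section{The Kloosterman zeta function}
\label{sec:zeta}

The aim of this section is Proposition~\ref{prop:zeta}, a bound of Lindel\"of
strength on average for the zeta functions of our Kloosterman sums.

Let $D=|L^*/L|$, and let $(\fe_\nu)$ be the standard orthonormal basis of
$\CC[L^*/L]$. Since $L$ has even rank, its Weil representation $\rho$ is a
unitary representation of $\SL(2,\ZZ)$ on this space. It satisfies
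\[
  \rho\begin{pmatrix}1&1\\0&1\end{pmatrix}\fe_\nu=e(Q(\nu))\fe_\nu,
  \qquad \rho(-I)\fe_\nu=-\fe_{-\nu}.
\]
For $\gamma=\left(\begin{smallmatrix}b&*\\q&d\end{smallmatrix}\right)$ with
$q>0$ and $m\in L^*$, Shintani's formula (\cite[Proposition~1.6]{Shintani},
\cite[Proposition~1.1]{Bruinier}) reads
\begin{equation}
  \label{eq:shintani}
  \langle\rho(\gamma)\fe_m,\fe_\mu\rangle
  =\frac{i}{q^2\sqrt D}\sum_{r\in(\mu+L)/qL}
  e\Bigl(\frac{bQ(r)-(m,r)+dQ(m)}{q}\Bigr).
\end{equation}

Put $\ba=\sum_\mu a(\mu)\fe_\mu$. By Remark~\ref{rmk:conventions}, $\ba$ is
fixed by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and
$\rho(-I)\ba=-\ba$. For $\nu\in L^*/L$ and $h\in Q(\nu)+\ZZ$, define
\begin{gather*}
  S(\nu,h;q)=\sumstar_{d\bmod q}\langle\rho(\gamma)^{-1}\ba,\fe_\nu\rangle
  \,e\Bigl(\frac{bn+dh}{q}\Bigr),\\
  Z(\nu,h;s)=\sum_{q\ge1}S(\nu,h;q)q^{-2s},\qquad\Ree s>1.
\end{gather*}
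Here $*$ means that $(d,q)=1$, and $\gamma$ is any matrix as above with bottom
row $(q,d)$. For $m\in L^*$ we abbreviate $S(m;q)=S(m+L,Q(m);q)$. Conjugating
\eqref{eq:shintani} gives
\begin{equation}
  \label{eq:gauss}
  \sumstar_{b\bmod q}\ \sum_{r\in L^*/qL}a(r)
  e\Bigl(\frac{-b(Q(r)-n)+(m,r)}{q}\Bigr)=iq^2\sqrt D\,S(m;q).
\end{equation}

\begin{lem}
\label{lem:weil}
Uniformly in $m\in L^*$, we have
$\sum_{q\le C}|S(m;q)|^2\ll C^{2+\varepsilon}$.
\end{lem}
\begin{proof}
Write $q=q_1q_2$, where $q_1$ is the largest divisor of $q$ prime to $2Dn$.
Consider the terms of \eqref{eq:gauss} with $r$ in a fixed class $\mu$ in the
support of $a$. Choose $\mu'$ with $q_1\mu'=\mu$ in $L^*/L$, and substitute
$r=q_2r_1+q_1r_2$, with $r_1\in L/q_1L$ and $r_2\in(\mu'+L)/q_2L$. Both
$q_1^2Q(r_2)$ and $2DQ(r_2)$ are integers, hence so is $Q(r_2)$. The sum
therefore factors into a sum modulo $q_1$ and a sum modulo $q_2$.

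The second factor is $O(q_2^3)$, by \eqref{eq:shintani} and unitarity. In the
first we complete the square. As the rank is even, the result is $\pm q_1^2$
times a classical Kloosterman sum modulo $q_1$ with one argument prime to
$q_1$. Weil's bound now gives $S(m;q)\ll q_1^{1/2+\varepsilon}q_2$. The lemma
follows, since $q_2$ takes $O(C^\varepsilon)$ values.
\end{proof}

Write $s=\sigma+it$ and $\tau=1+|t|$. For $\sigma>1/2$, let
\[
  \varphi_s(x)=(x-i)(1+x^2)^{-s-1/2},\qquad \Phi_s=\widehat{\varphi_s}.
\]

\begin{lem}
\label{lem:Phi}
For each $\varepsilon>0$ there is $c_0\in(0,1)$ such that, for
$\frac12+\varepsilon\le\sigma\le2$ and both choices of sign,
\[
  |\Phi_s(0)|^2\gg\tau^{-1},\qquad
  \int_{c_0\tau}^{\tau/c_0}|\Phi_s(\pm u)|^2\dd u\gg1.
\]
\end{lem}
\begin{proof}
The first bound follows from Stirling's formula, because
$\Phi_s(0)=-i\sqrt\pi\,\Gamma(s)/\Gamma(s+\frac12)$. We have
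$\varphi_s'/\varphi_s=(i-2sx)/(1+x^2)$ and $|\varphi_s|=(1+x^2)^{-\sigma}$. By
Plancherel's theorem, the measure $d\mu=|\Phi_s(u)|^2\dd u$ satisfies
\[
  \int d\mu\asymp1,\qquad \int u\dd\mu\ll1,\qquad
  \int u^2\dd\mu\asymp\tau^2,\qquad \int u^4\dd\mu\ll\tau^4.
\]
H\"older's inequality and the last two estimates give $\int|u|\dd\mu\gg\tau$.
For large $\tau$, the second estimate shows that each half-line contributes
$\gg\tau$ to this integral. The ranges $|u|<c_0\tau$ and $|u|>\tau/c_0$
contribute $O(c_0\tau)$. This proves the claim for large $\tau$.

If $\Phi_s$ vanished on a half-line, then $\varphi_s$ would extend
holomorphically to the upper or the lower half-plane, by the Paley--Wiener
theorem. This is impossible, since its continuation is unbounded near both $i$
and $-i$. The map $s\mapsto\Phi_s\in L^2(\RR)$ is continuous, so the claim for
bounded $\tau$ follows by compactness.
\end{proof}

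\begin{prop}
\label{prop:zeta}
Each $Z(\nu,h;s)$ extends holomorphically to $\Ree s>1/2$. For
$\frac12+\varepsilon\le\sigma\le2$ and $H\ge1$,
\[
  \sum_{\nu}\sum_{|h|\le H}|Z(\nu,h;s)|^2
  \ll\Bigl(1+\frac H\tau\Bigr)^7\tau^{2\sigma}.
\]
\end{prop}
\begin{proof}
For $z=x+iy$ in the upper half-plane, let $f_s(z)=y^se(nx)e^{-2\pi|n|y}$. Let
$\Gamma_\infty$ be the group of upper triangular matrices in $\SL(2,\ZZ)$. For
$\sigma>1$, define the Poincar\'e series of weight one
\[
  P(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\SL(2,\ZZ)}
  \frac{|qz+d|}{qz+d}\,f_s(\gamma z)\,\rho(\gamma)^{-1}\ba,
\]
where $(q,d)$ is the bottom row of $\gamma$. The summands are well defined by
the two invariance properties of $\ba$. Comparison with the Eisenstein series
shows that $P(\cdot,s)$ is bounded, uniformly for $\sigma$ in compact subsets
of $(1,\infty)$.

Consider $\scrL=-y^2(\partial_x^2+\partial_y^2)+iy\partial_x$ on the
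square-integrable forms of weight one and type $\rho$. This operator is
essentially self-adjoint, and its spectrum lies in $[\frac14,\infty)$, because
$\scrL-\frac14=\Lambda^*\Lambda$ for the Maass lowering operator $\Lambda$; see
\cite{Roelcke}. Differentiating $f_s$ gives
\[
  P(\cdot,s)=(4\pi|n|s-2\pi n)\bigl(\scrL-s(1-s)\bigr)^{-1}P(\cdot,s+1).
\]
The right-hand side is holomorphic in $\sigma>1/2$, with values in $L^2$. For
real $r$,
\[
  |\tfrac14+r^2-s(1-s)|=|s-\tfrac12+ir|\,|s-\tfrac12-ir|
  \ge(\sigma-\tfrac12)|s-\tfrac12|.
\]
By the spectral theorem, it follows that
\begin{equation}
  \label{eq:Pnorm}
  \norm{P(\cdot,s)}_{L^2}\ll1\qquad(\tfrac12+\varepsilon\le\sigma\le2).
\end{equation}

For $\sigma>1$, let $P^\flat(z,s)$ be obtained from $P(z,s)$ by omitting the
term $q=0$ and, in the terms with $q>0$, replacing $f_s(\gamma z)$ by
$(\Imm\gamma z)^se(nb/q)$. Since $|\gamma z-b/q|=q^{-1}|qz+d|^{-1}$, the series
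$P-f_s\ba-P^\flat$ is dominated termwise by a constant times
\begin{equation}
  \label{eq:remainder}
  \sum_{q\ge1}\sum_{d\in\ZZ}\frac{y^\sigma}{q|qz+d|^{2\sigma+1}}
  \ll y^{-\sigma}(1+y^{-1}).
\end{equation}
This holds for $\frac12\le\sigma\le2$, so $P^\flat$ also continues to
$\sigma>1/2$. For $\sigma>1$, Poisson summation over each class $d\bmod q$
gives
\begin{equation}
  \label{eq:fourier}
  \langle P^\flat(z,s),\fe_\nu\rangle
  =\sum_{h\in Q(\nu)+\ZZ}Z(\nu,h;s)\,y^{1-s}\Phi_s(hy)e(hx).
\end{equation}
Integrate this against $e(-hx)\chi(y)$ over $0\le x\le1$, $y>0$, with
$\chi\in C_c((0,\infty))$. We find that
$Z(\nu,h;s)\int y^{1-s}\Phi_s(hy)\chi(y)\dd y$ is holomorphic in $\sigma>1/2$.
By Lemma~\ref{lem:Phi}, we can choose $\chi$ so that the integral is non-zero
at any given $s$. Hence $Z(\nu,h;s)$ is holomorphic there, and
\eqref{eq:fourier} remains the Fourier expansion of $P^\flat$.

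Let $y_0=c_0\min\{1,\tau/H\}$. Each $\SL(2,\ZZ)$-orbit meets the region
$0\le x\le1$, $y\ge y_0$ in $O(y_0^{-1})$ points \cite[Lemma~2.10]{Iwaniec}. We
integrate $|P^\flat|^2y^{-2}$ over this region. By \eqref{eq:Pnorm},
\eqref{eq:remainder} and Parseval's identity,
\[
  \sum_{\nu,h}|Z(\nu,h;s)|^2\int_{y_0}^\infty y^{-2\sigma}|\Phi_s(hy)|^2\dd y
  \ll y_0^{-1}+y_0^{-2\sigma-3}\ll y_0^{-7}.
\]
For $|h|\le H$, the integral is $\gg\tau^{-2\sigma}$ by Lemma~\ref{lem:Phi}.
When $h\neq0$, this follows on substituting $u=|h|y$, since $|h|\gg1$ and
$|h|y_0\le c_0\tau$.
\end{proof}

\section{The dual sum}
\label{sec:dual}

We now apply the delta method to a smoothed count in a shell of radius about
$X$ and thickness $X/U$. Let $X$ be large, let $8\le U\le X$, and put
\[
  \Delta=\frac XU,\qquad Y=\frac{X}{10\sqrt U},\qquad c=4\pi iZ(0,0;1).
\]
For a smooth function $\psi$ supported in $[-2,2]$ and $X\le x\le3X$, define
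\[
  E_\psi(x)=\sum_{Q(v)=n}a(v)\psi\Bigl(\frac{v_0-x}\Delta\Bigr)
  -c\int_\RR\psi\Bigl(\frac{v_0-x}\Delta\Bigr)v_0\dd v_0 .
\]
Implied constants may depend on bounds for finitely many derivatives of $\psi$.

Fix an even smooth $\omega\ge0$ supported in $\{1\le|y|\le2\}$, with
$\int_0^\infty\omega=1$, and fix $\eta\in C_c^\infty((-1,1))$ with $\eta(0)=1$.
Let $c_Y=Y/\sum_{r\ge1}\omega(r/Y)$, so that $c_Y=1+O(Y^{-A})$. The identity of
\cite{DFI} states that, for $k\in\ZZ$,
\begin{equation}
  \label{eq:delta}
  \mathbf 1_{k=0}=\sum_{q\ge1}\ \sumstar_{b\bmod q}e(-bk/q)\,g_q(k),
\end{equation}
where
\[
  g_q(k)=\eta\Bigl(\frac k{Y^2}\Bigr)\frac{c_Y}{Y}\sum_{r\ge1}\frac1{qr}
  \Bigl(\omega\Bigl(\frac{qr}Y\Bigr)-\omega\Bigl(\frac k{qrY}\Bigr)\Bigr).
\]
Note that $g_q=0$ for $q\ge2Y$. For $G\in C_c^\infty((-1,1))$ and $\lambda>0$,
set
\[
  \scrD_\lambda(G)=\sum_{r\ge1}F(\lambda r),\qquad
  F(z)=\frac{\omega(z)}{|z|}\int_\RR G-\int_\RR\omega(y)G(zy)\dd y.
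\]
A change of variables shows that, for smooth $f$,
\begin{equation}
  \label{eq:gD}
  \int_\RR g_q(k)f(k/Y^2)\dd k=c_Y\scrD_{q/Y}(\eta f).
\end{equation}

\begin{lem}
\label{lem:D}
Let $G(z)=(Bz)^jG_0(z)e(B\kappa(z))$, where $B\in\RR$, $j\ge0$ is an integer,
$G_0\in C_c^\infty((-1,1))$, and $\kappa$ is real. Suppose that on $[-1,1]$ we
have $|\kappa'|\gg1$, and that $G_0$, $\kappa$ and each of their derivatives
are $O(1)$. Then, for every $l\ge0$,
\[
  (\lambda\partial_\lambda)^l\scrD_\lambda(G)\ll(1+\lambda|B|)^{-A},\qquad
  (\lambda\partial_\lambda)^l\bigl(\scrD_\lambda(G_0)-G_0(0)\bigr)\ll\lambda^A .
\]
\end{lem}
\begin{proof}
The function $F$ is even, smooth and supported in $[-2,2]$. Also $F(0)=-2G(0)$
and $\int F=0$. Poisson summation therefore gives
\[
  \scrD_\lambda(G)=G(0)+\frac1{2\lambda}\sum_{k\neq0}\widehat F(k/\lambda).
\]
With $\omega_1(y)=\omega(y)/|y|$, we have
\[
  \widehat F(\xi)=\widehat{\omega_1}(\xi)\int_\RR G
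  -\int_\RR\omega_1(y)\widehat G(\xi/y)\dd y.
\]
Integration by parts shows that $\int G\ll(1+|B|)^{-A}$. It also shows that
$\widehat G(\xi)$ and its derivatives are $O(|\xi|^{-A})$ when $|\xi|$ exceeds
a large multiple of $1+|B|$. Thus, if $\lambda(1+|B|)$ is below a small
constant, then $\scrD_\lambda(G)-G(0)$ and its derivatives are $O(\lambda^A)$.
This proves both claims in that range, the second being the case $B=j=0$.

In the remaining range we have $\lambda\gg1$ or $\lambda|B|\gg1$. Integration
by parts in $y$ gives $(z\partial_z)^lF(z)\ll(1+|Bz|)^{-A}$. Summing over
$z=\lambda r$ with $r\le2/\lambda$ proves the first claim, and the second
follows from it.
\end{proof}

\begin{prop}
\label{prop:dual}
Up to an error $O(X^{1+\varepsilon})$, the function $E_\psi(x)$ is a sum of
$O(X^\varepsilon)$ expressions
\begin{equation}
  \label{eq:block}
  \scrS(x)=\frac\Delta K\sum_{m\in\scrM}\sum_{q\ge1}\frac{S(m;q)}{q}\,
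  W_m(q,x)\,e\Bigl(-\frac{xu_m}q\Bigr),
\end{equation}
where $\scrM$ is a non-empty subset of $L^*-\{0\}$. Each expression has
parameters $C$, $K$ and $T\in\{1,2,4,\ldots\}$ such that the following hold,
with
\[
  M=CT/X,\qquad R=K+M.
\]
\begin{enumerate}[(1)]
\item We have $1\ll C\ll X/\sqrt U$, $T\ll X^\varepsilon U$, $K\ge C/X$ and
  $R\ll X^\varepsilon\sqrt U$.
\item One of three alternatives holds throughout $\scrM$: either
  $u_m=m_0-|m'|$, or $u_m=m_0+|m'|$, or $u_m=m_0$ and $|m'|<C/X$.
\item The $u_m$ are all negative or all non-negative. Moreover, $|m'|<2K$ and
  $T\le1+X|u_m|/C<2T$.
\item The function $W_m$ is supported in $[C/2,2C]\times[X/2,4X]$, and
  $(q\partial_q)^l(x\partial_x)^jW_m\ll_{l,j}1$.
\end{enumerate}
\end{prop}
\begin{proof}
Insert \eqref{eq:delta} with $k=Q(v)-n$, and apply Poisson summation on the
cosets of $qL$. The covolume of $L$ for the measure $dv_0\,dv'$ is $\sqrt D$.
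By \eqref{eq:gauss},
\[
  \sum_{Q(v)=n}a(v)\psi\Bigl(\frac{v_0-x}\Delta\Bigr)
  =i\sum_{q<2Y}\sum_{m\in L^*}\frac{S(m;q)}{q^2}J_q(m),
\]
where
\[
  J_q(m)=\int_V\psi\Bigl(\frac{v_0-x}\Delta\Bigr)g_q(Q(v)-n)\,
  e\Bigl(-\frac{(m,v)}q\Bigr)\dd v.
\]
Put $\xi=|m'|/q$ and $\varrho(k)=(v_0^2-2n-2k)^{1/2}$. For $X/2\le x\le4X$,
both $v_0$ and $\varrho(k)$ are $\asymp X$ on the support of the integrand.
Polar coordinates in $v'$ give
\begin{equation}
  \label{eq:J}
  \begin{aligned}
  J_q(m)&=\int_\RR\psi\Bigl(\frac{v_0-x}\Delta\Bigr)
  e\Bigl(-\frac{m_0v_0}q\Bigr)I(q,v_0)\dd v_0,\\
  I(q,v_0)&=\int_\RR g_q(k)\,\frac{2\sin(2\pi\xi\varrho(k))}{\xi}\dd k .
  \end{aligned}
\end{equation}

Suppose first that $m=0$. By \eqref{eq:gD}, we have
$I=4\pi c_Y\varrho(0)p(q/Y)$, where $p(\lambda)=\scrD_\lambda(G_0)$ and
$G_0(z)=\eta(z)\varrho(Y^2z)/\varrho(0)$. By Lemma~\ref{lem:D}, the Mellin
transform $\widetilde p(z)$ is holomorphic apart from a simple pole of residue
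$1$ at $z=0$, and it decays rapidly on vertical lines. Moving the contour to
$\Ree z=-1+\varepsilon$ and using Proposition~\ref{prop:zeta}, we get
\begin{align*}
  \sum_q\frac{S(0;q)}{q^2}p(q/Y)
  &=\frac1{2\pi i}\int_{1+i\RR}\widetilde p(z)Y^zZ(0,0;1+z/2)\dd z\\
  &=Z(0,0;1)+O(Y^{-1+\varepsilon}).
\end{align*}
Since $\varrho(0)=v_0+O(1/X)$ and $X\Delta/Y\ll X$, the term $m=0$ equals the
main term in $E_\psi$ up to $O(X^{1+\varepsilon})$.

For $m\neq0$, we use a smooth dyadic partition of unity to restrict $q$ to
$[C/2,2C]$. Suppose that $|m'|\ge C/X$. Write the sine in \eqref{eq:J} as a
difference of two exponentials, and note that
\[
  \xi\varrho(Y^2z)=\xi\varrho(0)+B\kappa(z),\qquad
  B=\frac{\xi Y^2}X,\qquad \kappa(z)=\frac{-2Xz}{\varrho(Y^2z)+\varrho(0)}.
\]
Here $|\kappa'|=X/\varrho\asymp1$, and $\lambda B\asymp|m'|/\sqrt U$ for
$\lambda=q/Y$. Applying $q\partial_q$ or $v_0\partial_{v_0}$ to
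$e(\pm B\kappa)$ multiplies it by $Bz$ times a function with bounded
derivatives, so Lemma~\ref{lem:D} covers all such derivatives. The function
$\xi(\varrho(0)-v_0)$ and its derivatives under these operators are
$O(|m'|/X)$. Hence
\[
  I(q,v_0)=\frac C{|m'|}\sum_\pm e(\pm\xi v_0)I_\pm(q,v_0),
\]
where
\begin{equation}
  \label{eq:amplitude}
  (q\partial_q)^l(v_0\partial_{v_0})^jI_\pm\ll(1+|m'|/\sqrt U)^{-A}.
\end{equation}
If instead $|m'|<C/X$, then $\xi\varrho\ll1$, and we do not split the sine.
Lemma~\ref{lem:D} with $B=0$ shows that $I/X$ satisfies \eqref{eq:amplitude}.

Now substitute $v_0=x+\Delta y$ in \eqref{eq:J} and integrate by parts in $y$.
With $K_m=\max\{|m'|,C/X\}$, we find that $J_q(m)$ is a sum of at most two
terms
\[
  \frac{\Delta C}{K_m}e\Bigl(-\frac{xu_m}q\Bigr)W(q,x),
\]
where $u_m$ is as in (2) and
\[
  (q\partial_q)^l(x\partial_x)^jW
  \ll(1+|m'|/\sqrt U)^{-A}(1+\Delta|u_m|/C)^{-A}.
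\]
As $S(m;q)\ll q$, the terms with $|m'|>X^\varepsilon\sqrt U$ or
$|u_m|>X^\varepsilon C/\Delta$ are negligible. We sort the other terms by the
alternative in (2), the sign of $u_m$, and the dyadic sizes of $XK_m/C$ and
$1+X|u_m|/C$. Finally we insert a smooth cutoff in $x$ equal to $1$ on
$[X,3X]$. This gives \eqref{eq:block} and (1)--(4).
\end{proof}

\section{Pairs of dual vectors}
\label{sec:pairs}

Throughout this section we fix one of the sums \eqref{eq:block}. For
$m\in\scrM$ we have $|u_m|<2M$, and also $|u_m|\ge M/2$ if $T\ge2$. Since
$2Q(m)=(m_0-|m'|)(m_0+|m'|)$, in each of the three alternatives
\begin{equation}
  \label{eq:sizes}
  |m|\ll R,\qquad |Q(m)|\ll MR\ll X^\varepsilon T.
\end{equation}
The last inequality is the reason for our choice of $Y$: it puts the
frequencies in the range where Proposition~\ref{prop:zeta} loses nothing.
Define
\begin{gather*}
  \scrN=\#\{(m,\tilde m)\in\scrM^2:\ Q(m)=Q(\tilde m),\
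  |u_m-u_{\tilde m}|\le C/X\},\\
  \Xi=T\scrN/K^2.
\end{gather*}
For a function $f$ on $[X,3X]$, let $\norm f_\infty$ be its supremum norm, and
let $\norm f_2^2=X^{-1}\int_X^{3X}|f|^2$.

\begin{lem}
\label{lem:bilinear}
We have
\[
  \norm\scrS_\infty\ll X^\varepsilon\Delta(T\Xi)^{1/2},\qquad
  \norm\scrS_2\ll X^\varepsilon\Delta\,\Xi^{1/2}.
\]
\end{lem}
\begin{proof}
By Mellin inversion,
\[
  W_m(q,x)=\iint\alpha_m(t_1,t_2)(q/C)^{it_1}x^{it_2}\dd t_1\dd t_2,
\]
where $\alpha_m$ decays rapidly, uniformly in $m$. It therefore suffices to
treat $W_m=\alpha_m\vartheta(q/C)$, with $|\alpha_m|\le1$ and
$\vartheta\in C_c^\infty((1/4,4))$. The bounds below depend polynomially on
finitely many derivatives of $\vartheta$, so they can be integrated over $t_1$
and $t_2$.

Let $H\ll X^\varepsilon T$ be an upper bound for $1+|Q(m)|$ on $\scrM$, and put
\begin{align*}
  Z^*_{\nu,h}(t)&=\sum_qS(\nu,h;q)\vartheta(q/C)q^{-1-2it}\\
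  &=\frac1{2\pi i}\int_{\varepsilon+i\RR}\widetilde\vartheta(z)C^z
  Z(\nu,h;\tfrac12+it+\tfrac z2)\dd z.
\end{align*}
Proposition~\ref{prop:zeta} and Minkowski's inequality give
\begin{equation}
  \label{eq:Zstar}
  \sum_\nu\sum_{|h|\le H}|Z^*_{\nu,h}(t)|^2
  \ll X^\varepsilon(1+T/\tau)^7\tau^{1+\varepsilon},\qquad\tau=1+|t|.
\end{equation}

If $T=1$, we absorb $e(-xu_m/q)$ into $W_m$ before separating the variables. In
this case $\scrN$ counts all pairs with $Q(m)=Q(\tilde m)$. Both claims follow
on grouping the $m$ according to $(m+L,Q(m))$, and applying Cauchy--Schwarz and
\eqref{eq:Zstar} with $t=0$.

Let $T\ge2$. Then $y=x|u_m|/q\asymp T$ in every term. Choose a fixed
$\vartheta_1\in C_c^\infty((0,\infty))$ with $\vartheta_1(y/T)=1$ for these
$y$. With the sign determined by that of the $u_m$, write
\[
  e(\mp y)\vartheta_1(y/T)=\int_\RR G(t)y^{2it}\dd t.
\]
The second derivative test gives $G(t)\ll T^{-1/2}$. Integration by parts gives
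$G(t)\ll(T+|t|)^{-A}$ unless $|t|\asymp T$. We obtain
\[
  \scrS(x)=\frac\Delta K\int_\RR F(t)x^{2it}\dd t,\qquad
  F(t)=G(t)\sum_{\nu,h}r_{\nu,h}(t)Z^*_{\nu,h}(t),
\]
where
\[
  r_{\nu,h}(t)=\sum_{\substack{m\in\scrM\cap(\nu+L)\\Q(m)=h}}
  \alpha_m|u_m|^{2it}.
\]
By Cauchy--Schwarz and \eqref{eq:Zstar},
\[
  |F(t)|^2\ll X^\varepsilon(1+|t|/T)^{-4}\sum_{\nu,h}|r_{\nu,h}(t)|^2.
\]

The integral of $\sum|r_{\nu,h}|^2$ over any interval of length $T$ is
$O(T\scrN)$. To see this, majorize the indicator function of the interval by a
non-negative function of integral $O(T)$ whose Fourier transform is supported
in $[-1/(10T),1/(10T)]$, and expand the square. Only pairs with
$|\log(u_m/u_{\tilde m})|\le1/(2T)$ contribute, and these satisfy
$|u_m-u_{\tilde m}|\le M/T=C/X$. Consequently
\[
  \int_\RR|F(t)|^2(1+|t|/T)^2\dd t\ll X^\varepsilon T\scrN.
\]
The first claim now follows from Cauchy--Schwarz, and the second from
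Plancherel's theorem in the variable $\log x$.
\end{proof}

To estimate $\scrN$, we first count lattice points in a slab. Let
\[
  \scrA(B,\delta)=\#\{\ell\in L^*:|\ell|\le B,\ |\ell_0|\le\delta\}.
\]

\begin{lem}
\label{lem:slab}
For $B\gg1$ and $\delta>0$, we have $\scrA(B,\delta)\ll B^3(1+\delta)$. If $w$
is Diophantine, then $\scrA(B,\delta)\ll B^{2+\varepsilon}+B^3\delta$.
\end{lem}
\begin{proof}
The first bound is a volume estimate. For the second, we may assume that $B$ is
large and that $\delta\ge B^{-1+\varepsilon}$. Majorize the indicator function
of the slab by a non-negative Schwartz function of integral $O(B^3\delta)$
whose Fourier transform is supported in
\[
  \{z\in V:|z_0|\le1/\delta,\ |z'|\le1/B\}.
\]
By \eqref{eq:dioph}, this set contains no non-zero vector of $L$. Poisson
summation gives $\scrA(B,\delta)\ll B^3\delta$.
\end{proof}

\begin{lem}
\label{lem:pairs}
There is a constant $K_0>0$ with the following properties.
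\begin{enumerate}[(i)]
\item If $K\ge K_0$, then $\scrN\ll RK^4(1+R/T)$. If in addition $w$ is
  Diophantine, then $\scrN\ll X^\varepsilon RK^3(1+KR/T)$.
\item If $K<K_0$, then $M\gg1$ and $\scrN=\#\scrM\ll M$. If in addition $w$ is
  Diophantine, then $\scrN\ll X^\varepsilon M^2K^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(m,\tilde m)$ be counted by $\scrN$, and put $\ell=m-\tilde m$. We claim
that
\begin{equation}
  \label{eq:ell}
  |\ell_0|\ll R/T,\qquad |\ell|\ll K,\qquad (m,\ell)=Q(\ell).
\end{equation}
The first bound is clear if $T=1$ or if $u_m=m_0$. Otherwise
$m_0=u_m/2+Q(m)/u_m$ and $|u_m|\asymp M$, so \eqref{eq:sizes} gives
\[
  |\ell_0|\ll|u_m-u_{\tilde m}|(1+R/M)\ll R/T.
\]
The second bound follows, since $|\ell'|<4K$ and $R/T\le K+C/X\le2K$. The last
assertion restates $Q(m)=Q(m-\ell)$.

Choose $K_0$ so small that $K<K_0$ forces $\ell=0$. Since $\scrM$ contains a
non-zero vector, we have $R\gg1$, so we may also arrange that $K<K_0$ forces
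$R\asymp M$. The set $\scrM$ then lies in a tube of length $O(M)$ and bounded
radius, which proves the first part of (ii). Suppose that $w$ is Diophantine.
Then every non-zero $z\in L^*$ with $|z|\ll R$ and $|z'|\ll K$ has
$|z|\gg X^{-\varepsilon}/K$. Applied to the elements of $\scrM$, this gives
$MK\gg X^{-\varepsilon}$. Applied to their differences, it gives
$\#\scrM\ll1+X^\varepsilon MK$. Together these prove the rest of (ii).

Now let $K\ge K_0$. We can cover $\scrM$ by $O(R/K)$ balls of radius $K$, so
the pairs with $\ell=0$ number $O(RK^3)$. Fix $\ell\neq0$, and write
$\ell=g\ell_1$ with $g\ge1$ an integer and $\ell_1$ primitive in $L^*$. The
lattice $\ell_1^\perp\cap L^*$ is the kernel of a primitive integral linear
form of norm $\asymp|\ell_1|$. It therefore has covolume $\asymp|\ell_1|$, and
it contains three independent vectors of length $O(|\ell_1|)=O(K)$. By
Minkowski's second theorem, each of its translates has $O(K^3/|\ell_1|)$ points
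in a ball of radius $K$. Thus \eqref{eq:ell} leaves $O(RK^2/|\ell_1|)$ choices
for $m$. Splitting $|\ell_1|$ into dyadic ranges, we get
\[
  \scrN\ll RK^3+RK^2\sum_{g\ll K}\
  \sum_{\substack{1\ll B\ll K/g\\B\text{ dyadic}}}\frac{\scrA(B,O(R/T))}{B}.
\]
By Lemma~\ref{lem:slab}, the double sum is $O(K^2(1+R/T))$ in general, and
$O(X^\varepsilon(K+K^2R/T))$ if $w$ is Diophantine. This proves (i).
\end{proof}

\section{Bounds on \texorpdfstring{$E(X,w)$}{the error term}}
\label{sec:bounds}

\begin{prop}
\label{prop:shell}
Let $8\le U\le X$.
\begin{enumerate}[(i)]
\item For every $w$,
\begin{align*}
  \norm{E_\psi}_\infty&\ll X^\varepsilon
  \bigl(XU^{3/4}+\min\{XU,X^{5/4}U^{1/4}\}\bigr),\\
  \norm{E_\psi}_2&\ll X^\varepsilon\bigl(XU^{1/4}+X^{7/6}\bigr).
\end{align*}
\item If $w$ is Diophantine, then
  $\norm{E_\psi}_\infty\ll X^{1+\varepsilon}U^{1/2}$ and
  $\norm{E_\psi}_2\ll X^{1+\varepsilon}$.
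\end{enumerate}
\end{prop}
\begin{proof}
By Proposition~\ref{prop:dual}, it is enough to prove these bounds for each sum
$\scrS$. In this proof we suppress factors $X^\varepsilon$, so that $T\ll U$
and $K,M,R\ll\sqrt U$.

Suppose that $w$ is Diophantine. Lemma~\ref{lem:pairs} gives $\Xi\ll RK(T+KR)$
for $K\ge K_0$, and $\Xi\ll TM^2$ for $K<K_0$. In both cases $\Xi\ll U^2$, and
Lemma~\ref{lem:bilinear} gives (ii).

Now let $w$ be arbitrary. If $K\ge K_0$, then $\Xi\ll RK^2(T+R)\ll U^{5/2}$.
Hence $\norm\scrS_\infty\ll XU^{3/4}$ and $\norm\scrS_2\ll XU^{1/4}$.

It remains to consider $K<K_0$, where the dual vectors lie close to the line
$\RR w$. As $K\ge M/T$, Lemma~\ref{lem:pairs} gives $\Xi\ll T^3/M$, and
therefore
\begin{equation}
  \label{eq:axis1}
  \norm\scrS_\infty\ll XUM^{-1/2},\qquad
  \norm\scrS_2\ll XU^{1/2}M^{-1/2}.
\end{equation}
For a second estimate, let $\scrS_m(x)$ be the sum over $q$ in \eqref{eq:block}
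for a single $m$. Lemma~\ref{lem:weil} gives $\norm{\scrS_m}_\infty\ll C^{1/2}$.
Integration by parts gives
\[
  \frac1X\int_\RR W_m(q,x)\overline{W_m(\tilde q,x)}\,
  e\Bigl(\frac{xu_m}{\tilde q}-\frac{xu_m}q\Bigr)\dd x
  \ll\Bigl(1+\frac{T|q-\tilde q|}C\Bigr)^{-2},
\]
so the same lemma also gives $\norm{\scrS_m}_2^2\ll1+C/T$. We sum over $m$,
using $\#\scrM/K\ll M/K\le T$ and $CT=XM$, and obtain
\begin{equation}
  \label{eq:axis2}
  \norm\scrS_\infty\ll X^{3/2}U^{-1/2}M^{1/2},\qquad
  \norm\scrS_2\ll X+X^{3/2}U^{-1}M^{1/2}.
\end{equation}
Recall that $M\gg1$. Thus $\norm\scrS_\infty\ll XU$, while the geometric mean
of the two bounds for $\norm\scrS_\infty$ is $X^{5/4}U^{1/4}$. Finally,
\eqref{eq:axis1} and \eqref{eq:axis2} give
\[
  \norm\scrS_2\ll X+(XU^{1/2}M^{-1/2})^{2/3}(X^{3/2}U^{-1}M^{1/2})^{1/3}
  \ll X^{7/6}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
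We may assume that $X$ is large. Let $N^+(x)$ be the part of $N(x,w)$ with
$v_0>0$. Since $a$ is even, $N(x,w)=2N^+(x)+O(1)$. Fix a smooth non-increasing
function $\theta$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$,
and put
\begin{align*}
  N_\Delta(x)&=\sum_{Q(v)=n,\ v_0>0}a(v)\theta\Bigl(\frac{v_0-x}\Delta\Bigr),\\
  F_\Delta(x)&=N_\Delta(x)
  -c\int_0^\infty\theta\Bigl(\frac{v_0-x}\Delta\Bigr)v_0\dd v_0.
\end{align*}
Let $U_0\in[8,X]$ be a power of $2$, and let $\Delta_0=X/U_0$. Since $a\ge0$,
we have $N_{\Delta_0}(x)\le N^+(x)\le N_{\Delta_0}(x+\Delta_0)$. Hence, for
$X\le x\le2X$,
\begin{equation}
  \label{eq:sandwich}
  |E(x,w)|\ll|F_{\Delta_0}(x)|+|F_{\Delta_0}(x+\Delta_0)|+X^2/U_0.
\end{equation}

For $\Delta=X/U$ we have $F_\Delta-F_{2\Delta}=E_\psi$, with
$\psi(y)=\theta(y)-\theta(y/2)$. So $F_{\Delta_0}-F_{X/8}$ is a sum of
$O(\log X)$ functions $E_\psi$ with $U\le U_0$. To bound $F_{X/8}(x)$, apply a
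smooth partition of unity in $\log v_0$. Up to $O(1)$, this expresses
$F_{X/8}(x)$ as a sum of $O(\log X)$ values of functions $E_\psi$. In these,
$U=8$, the parameter $X$ is replaced by some $X'\ll X$, and $\psi$ has
uniformly bounded derivatives. Proposition~\ref{prop:shell}(i) gives
$F_{X/8}(x)\ll X^{1+\varepsilon}$.

For arbitrary $w$, \eqref{eq:sandwich} and Proposition~\ref{prop:shell}(i) now
bound $|E(X,w)|$ and the root mean square of $E$, respectively, by
$X^\varepsilon$ times
\[
  XU_0^{3/4}+X^{5/4}U_0^{1/4}+X^2/U_0
  \qquad\text{and}\qquad
  XU_0^{1/4}+X^{7/6}+X^2/U_0.
\]
The choices $U_0\asymp X^{4/7}$ and $U_0\asymp X^{4/5}$ prove (i). For
Diophantine $w$, the two expressions become $XU_0^{1/2}+X^2/U_0$ and
$X+X^2/U_0$. The choices $U_0\asymp X^{2/3}$ and $U_0\asymp X$ prove (ii).
\end{proof}

\appendix
\section{Orbits defined by congruences}
\label{app:orbits}

\begin{proof}[Proof of Corollary~\ref{cor:orbits}]
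In each case we find $L$, $n$ and a periodic set such that the solutions of
$Q(v)=n$ in that set correspond two-to-one to the elements of $\Gamma\Omega$.
The counting function is then $\frac12N(\sqrt{2n}\,X,w)$ for points, and
$\frac12N(\sqrt{2|n|(X^2-1)},w)$ for planes. Thus Theorem~\ref{thm:main}
applies.

(a) Let $L$ be the lattice of Hermitian matrices
$v=\left(\begin{smallmatrix}\alpha&\beta\\\bar\beta&\delta\end{smallmatrix}\right)$
over $\ZZ[i]$, with $Q=\det$, $n=1$ and $a=1$. The group $\SL(2,\ZZ[i])$ acts
by $v\mapsto\gamma v\gamma^*$, and the identity matrix corresponds to $j$. In
the orbit of a positive definite solution, choose an element with $\delta$
minimal. A translation gives $|\beta|^2\le\delta^2/2$, and minimality gives
$\alpha\ge\delta$. Then $1=\alpha\delta-|\beta|^2\ge\delta^2/2$, so $v$ is the
identity matrix. The solutions therefore form one orbit up to sign. The
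constant in \eqref{eq:picard} is identified by the known main term \cite{LP}.

(b) Let $L=\ZZ^4$, $Q=kx_1^2-x_2^2-x_3^2-x_4^2$ and $n=k$. Impose the condition
that $k$ divides $x_2$, $x_3$ and $x_4$. It is equivalent to
$\frac12(v,L)\subset k\ZZ$, so it is $\Gamma$-invariant. For such a solution we
have $L=\ZZ v\oplus(v^\perp\cap L)$, and $-\frac12(\cdot,\cdot)$ is positive
definite and unimodular on the second summand. Every such lattice of rank three
is isometric to the standard lattice $\ZZ^3$. Hence $v$ lies in the orbit of
$(1,0,0,0)$.

(c) This is a standard consequence of strong approximation (cf.~\cite{BR}).
Write $\Omega=\Pi_{v_*}$ and $n=Q(v_*)$. Let $G=\Spin(L\otimes\QQ)$, and let
$\Gamma=G(\QQ)\cap K_f$ with $K_f\subset G(\Af)$ compact and open. The
stabilizer of $v_*$ is $G_*=\Spin(v_*^\perp)$. It is connected, so the orbit map
from $G(\Af)$ to the adelic points of the quadric $Q=n$ is open, by Hensel's
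lemma and Lang's theorem. Therefore $K_fv_*$ is the intersection of this
quadric with a compact open subset of $L\otimes\Af$. Its rational points are
thus the solutions of $Q(v)=n$ in a finite union of cosets of a lattice.

We claim that these rational points form the single orbit $\Gamma v_*$. Let $v$
be one of them. By Witt's theorem, a rational rotation takes $v_*$ to $v$. The
space $v_*^\perp$ is indefinite and ternary, so the spinor norm on its rational
rotations is surjective \cite[101:8]{OMeara}. We may therefore write $v=gv_*$
with $g\in G(\QQ)$. The open set $g^{-1}K_f\cap G_*(\Af)$ is non-empty. Since
$G_*$ is simply connected and $G_*(\RR)\cong\SL(2,\RR)$ is not compact,
$G_*(\QQ)$ is dense in $G_*(\Af)$ \cite[Theorem~7.12]{PlR}. So this open set
contains some $g_*\in G_*(\QQ)$. Then $gg_*\in\Gamma$ and $gg_*v_*=v$, which
proves the claim.

Finally, we add the negatives of the cosets, choose a lattice containing all of
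them, and multiply $Q$ by a positive integer to make this lattice even.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} N.~Andersen and G.~Anderson, \emph{Transcendental formulas for the
coefficients of Ramanujan's mock theta functions}, arXiv:2509.02777.

\bibitem{BBHM} A.~Balog, A.~Bir\'o, G.~Harcos and P.~Maga, \emph{The prime
geodesic theorem in square mean}, J. Number Theory \textbf{198} (2019),
239--249.

\bibitem{BR} M.~Borovoi and Z.~Rudnick, \emph{Hardy--Littlewood varieties and
semisimple groups}, Invent. Math. \textbf{119} (1995), 37--66.

\bibitem{Bruinier} J.~H. Bruinier, \emph{Borcherds products on $O(2,l)$ and
Chern classes of Heegner divisors}, Lecture Notes in Math. 1780, Springer, 2002.

\bibitem{CCLR} D.~Chatzakos, G.~Cherubini, S.~Lester and M.~S. Risager,
\emph{The hyperbolic circle problem over Heegner points}, preprint, 2025.

\bibitem{CD} D.~Chatzakos and P.~Dimakis, \emph{Square root cancellation in the
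hyperbolic lattice counting problem over cocompact groups}, arXiv:2609.33829.

\bibitem{CK} G.~Cherubini and C.~Katsivelos, \emph{Local average in the
hyperbolic sphere problem}, arXiv:2503.20455.

\bibitem{DI} J.-M. Deshouillers and H.~Iwaniec, \emph{Kloosterman sums and
Fourier coefficients of cusp forms}, Invent. Math. \textbf{70} (1982), 219--288.

\bibitem{DFI} W.~Duke, J.~Friedlander and H.~Iwaniec, \emph{Bounds for
automorphic $L$-functions}, Invent. Math. \textbf{112} (1993), 1--8.

\bibitem{DRS} W.~Duke, Z.~Rudnick and P.~Sarnak, \emph{Density of integer
points on affine homogeneous varieties}, Duke Math. J. \textbf{71} (1993),
143--179.

\bibitem{EGM} J.~Elstrodt, F.~Grunewald and J.~Mennicke, \emph{Groups acting on
hyperbolic space}, Springer, 1998.

\bibitem{GG} S.~Ganguly and R.~Guria, \emph{Distribution of integer points on
determinant surfaces and a mod-$p$ analogue}, arXiv:2508.14793.

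\bibitem{GS} D.~Goldfeld and P.~Sarnak, \emph{Sums of Kloosterman sums},
Invent. Math. \textbf{71} (1983), 243--250.

\bibitem{HB} D.~R. Heath-Brown, \emph{A new form of the circle method, and its
application to quadratic forms}, J. Reine Angew. Math. \textbf{481} (1996),
149--206.

\bibitem{Iwaniec} H.~Iwaniec, \emph{Spectral methods of automorphic forms},
2nd ed., Amer. Math. Soc., 2002.

\bibitem{Laaksonen} N.~Laaksonen, \emph{Lattice point counting in sectors of
hyperbolic $3$-space}, arXiv:1511.00580.

\bibitem{LP} P.~D. Lax and R.~S. Phillips, \emph{The asymptotic distribution of
lattice points in Euclidean and non-Euclidean spaces}, J. Funct. Anal.
\textbf{46} (1982), 280--350.

\bibitem{LS} W.~Luo and P.~Sarnak, \emph{Quantum ergodicity of eigenfunctions
on $\PSL_2(\ZZ)\backslash\HH^2$}, Publ. Math. IH\'ES \textbf{81} (1995),
207--237.

\bibitem{OMeara} O.~T. O'Meara, \emph{Introduction to quadratic forms},
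Springer, 1963.

\bibitem{PR} R.~Phillips and Z.~Rudnick, \emph{The circle problem in the
hyperbolic plane}, J. Funct. Anal. \textbf{121} (1994), 78--116.

\bibitem{PlR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number
theory}, Academic Press, 1994.

\bibitem{Roelcke} W.~Roelcke, \emph{Das Eigenwertproblem der automorphen Formen
in der hyperbolischen Ebene, I}, Math. Ann. \textbf{167} (1966), 292--337.

\bibitem{RS} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of
arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994),
195--213.

\bibitem{Sardari} N.~T. Sardari, \emph{Optimal strong approximation for
quadratic forms}, Duke Math. J. \textbf{168} (2019), 1887--1927.

\bibitem{Selberg} A.~Selberg, \emph{On the estimation of Fourier coefficients
of modular forms}, Proc. Sympos. Pure Math. VIII, Amer. Math. Soc., 1965, 1--15.

\bibitem{Shintani} T.~Shintani, \emph{On construction of holomorphic cusp forms
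of half integral weight}, Nagoya Math. J. \textbf{58} (1975), 83--126.

\bibitem{Voskou} M.~Voskou, \emph{Square-root cancellation in three hyperbolic
counting problems via maximal estimates}, arXiv:2611.26738.

\end{thebibliography}

\end{document}
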